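# Monochromatic or rainbow triangles in every colouring of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a non-equilateral triangle. We prove that every colouring of the Euclidean plane, with any number of colours, contains a congruent copy of $T$ that is monochromatic or rainbow. This answers a question of Gehér, Sagdeev and Tóth. It was previously known for 36 shapes. The analytic input is that every radial positive definite function on the plane, measurable or not, is continuous away from the origin.

## 1. Introduction

A *triangle* is a set of three non-collinear points, and a *copy* is a congruent copy. Colourings are arbitrary maps. A set is *rainbow* if its points have distinct colours. Write $\mathbb R^d\to_{\rm MR}T$ if every colouring of $\mathbb R^d$ contains a monochromatic or rainbow copy of $T$.

### Previous results

Erdős, Graham, Montgomery, Rothschild, Spencer and Straus [7] conjectured that every two-colouring of the plane contains a monochromatic copy of every non-equilateral triangle. Alternating half-open strips show that equilateral triangles must be excluded. Rauch-Müller and Sagdeev [14] report that a solution, with a Lean verification, was announced online on 19 October 2026.

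For an unrestricted number of colours, the following was known.

- Mao, Ozeki and Wang [12] introduced the problem and treated the triangle with sides $1,\sqrt3,2$ in $\mathbb R^3$.
- $\mathbb R^3\to_{\rm MR}T$ for right triangles (Cheng and Xu [2]) and acute triangles (Gehér, Sagdeev and Tóth [9]).
- $\mathbb R^4\to_{\rm MR}T$ for obtuse triangles (Fang, Ge, Shu, Xu, Xu and Yang [8]).
- $\mathbb R^2\to_{\rm MR}T$ for 36 shapes, by computer search (Rauch-Müller and Sagdeev [14], November 2026).

Gehér, Sagdeev and Tóth asked whether the plane suffices for all non-equilateral triangles. A positive answer is Conjecture 2 of [14].

### New results

**Theorem 1.** *If $T$ is a non-equilateral triangle, then $\mathbb R^2\to_{\rm MR}T$.*

With [9], this determines the least dimension for every triangle: it is 3 for equilateral triangles and 2 otherwise. The convention in [14] also counts collinear triples as triangles. Theorem 1 does not cover those.

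The analytic input is the following. Here $J_0$ is the Bessel function.

**Theorem 2.** *Let $\phi$ be a rotation-invariant positive definite function on $\mathbb R^2$, not assumed measurable. There is a finite positive measure $\nu$ on $[0,\infty)$ such that*
$$\phi(z)=\int J_0(t|z|)\,d\nu(t)\qquad\text{for all }z\ne0.$$

For measurable $\phi$ this is due to Crum [3]. On points with algebraic coordinates it follows from OpenAI's rigidity theorem [13, Theorem 2.3]; see [10]. Our proof does not use these results. I have not seen the announced two-colour proof, which may overlap with Theorem 2, and I do not claim the two-colour case of Theorem 1 as new.

**Corollary 3.** *In every finite colouring of the plane, every sufficiently large real number is the distance of a monochromatic pair.*

Applied to an unbounded algebraically independent set of distances, this disproves a conjecture of Bukh [1], as stated in [6]. Davies [5] proved the analogue in $\mathbb R^4$ for distances with rational squares. The planar case for algebraic distances follows from [13].

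### Method and credit

Davies, McCarty and Pilipczuk [6], extending [4], bound the spectrum of a distance graph by combining two facts. A nontrivial frequency can resonate in only boundedly many of a large family of equivalent directions, and in the remaining directions polynomial exponential sums cancel. Steps 1 and 2 of Section 2 are Hilbert-space versions of these facts. We apply them to Chebyshev polynomials, which lets us pass from polynomial families of distances to a single distance.

Theorem 1 is then proved by making a counterexample successively more regular. Section 4 makes it measurable, Section 5 makes it locally constant on a dense open set, and Section 6 rules that out.

The scheme of passing through an invariant random colouring and its continuous factor comes from [13]. Section 5 is in the spirit of the regularity theory of functional equations [11]. Section 6 uses height functions like those of lozenge tilings [15].

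## 2. Radial positive definite functions

Identify the plane with $\mathbb C$, and let $\mathbb T$ be the unit circle. Consider a unitary representation of the orientation-preserving isometries on a Hilbert space $H$, with no continuity assumption. Write $\tau_z$ for translations and $R_u$ for rotations about $0$, so that $R_u\tau_zR_u^{-1}=\tau_{uz}$. Let $H_c$ be the closed invariant subspace of vectors $F$ for which $z\mapsto\tau_zF$ is continuous.

**Proposition 4.** *If $F\perp H_c$ and $R_uF=F$ for all $u\in\mathbb T$, then $\langle\tau_zF,F\rangle=0$ for all $z\neq0$.*

*Proof.* Assume $\|F\|=1$, and put $\phi(z)=\langle\tau_zF,F\rangle$. This function is radial.

**Step 1: many directions.** For $u\in\mathbb T$, let $H_u$ be the closed subspace of vectors $F'$ for which $t\mapsto\tau_{tu}F'$ is continuous on $\mathbb R$. Let $P_u$ be its orthogonal projection.

Each $P_u$ commutes with translations. It therefore preserves every $H_{u'}$, and so commutes with every $P_{u'}$. If $u'\ne\pm u$, then $P_uP_{u'}$ is the projection onto $H_u\cap H_{u'}=H_c$.

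Thus the vectors $P_uF$ in non-parallel directions are orthogonal, and their squared norms sum to at most 1. By rotation invariance these norms are all equal. Hence they vanish, and $F\perp H_1$.

**Step 2: Weyl cancellation.** Take an invariant mean on the discrete group $\mathbb R/\mathbb Z$. Applying it to $\sum_{k\in\mathbb Z}f(\cdot+k)$ defines a positive translation-invariant integral $\int^*f$ for all bounded functions $f$ of bounded support. It gives each interval its length. We integrate vector-valued functions weakly.

Put $I=[-1,1]$. We claim that for every nonconstant real polynomial $p$,
$$w_p:=\int_I^*\tau_{p(x)}F\,dx=0.\tag{1}$$

If $p(x)=\alpha x+\beta$, then $\|\tau_tw_p-w_p\|\le2|t/\alpha|$ for real $t$, so $w_p\in H_1$. The integrand is orthogonal to $H_1$, so $w_p=0$.

For higher degrees we use induction. Choose distinct $h_1,\dots,h_N\in(0,1/N)$. For $j\ne k$, the polynomial $p(x+h_j)-p(x+h_k)$ is nonconstant and of lower degree. By Cauchy–Schwarz,
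$$\Big\|\int_I^*\frac1N\sum_j\tau_{p(x+h_j)}F\,dx\Big\|^2\le\frac2{N^2}\sum_{j,k}\int_I^*\phi\big(p(x+h_j)-p(x+h_k)\big)\,dx=\frac4N.$$
The vector on the left is within $2/N$ of $w_p$. Letting $N\to\infty$ proves (1).

**Step 3: a single distance.** Fix $r>0$, and put $\gamma(x)=x+i\sqrt{1-x^2}\in\mathbb T$ for $x\in I$. On the group of finitely supported integer sequences $(n_j)_{j\in\mathbb Z}$, define
$$\Phi(n)=\frac12\int_I^*\phi\Big(r\sum_jn_j\gamma(x)^j\Big)dx.$$
This function is positive definite and $\Phi(0)=1$. It is shift-invariant because $\phi$ is radial. By Bochner's theorem there is a stationary $\mathbb T$-valued process $(Z_j)$ with $\mathbb E\prod_jZ_j^{n_j}=\Phi(n)$. In particular, $\mathbb EZ_0=\phi(r)$.

We have $\gamma^j+\gamma^{-j}=2C_j$, where $C_j$ is the Chebyshev polynomial of degree $j$. Applying (1) to $2r(C_j-C_k)$ shows that the variables $Z_jZ_{-j}$, $j\ge1$, are orthonormal.

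Let $\mathcal I_q$ be the σ-algebra invariant under the $q$-th power of the shift, and put $Y_q=\mathbb E[Z_0\mid\mathcal I_q]$. By stationarity,
$$\mathbb E\big[\overline{Y_q}^{\,2}Z_{qj}Z_{-qj}\big]=\mathbb E\big[\overline{Y_q}^{\,2}Z_{2qj}Z_0\big].$$
The left side tends to zero as $j\to\infty$, by Bessel's inequality. Average over $j$ and apply the mean ergodic theorem. Since $\mathcal I_q\subset\mathcal I_{2q}$, we get
$$0=\mathbb E\big[\overline{Y_q}^{\,2}Y_{2q}Z_0\big]=\mathbb E\big[\overline{Y_q}^{\,2}Y_{2q}^2\big].$$

Take $q=m!$ and let $m\to\infty$. By martingale convergence, $Y_q$ and $Y_{2q}$ both converge boundedly to $Y=\mathbb E[Z_0\mid\bigvee_k\mathcal I_k]$. Hence $\mathbb E|Y|^4=0$, and $\phi(r)=\mathbb EY=0$. ∎

*Proof of Theorem 2.* The kernel $\phi(z-w)$ gives a representation as above with a rotation-invariant vector $F$ such that $\phi(z)=\langle\tau_zF,F\rangle$. The components of $F$ in $H_c$ and $H_c^\perp$ are both rotation-invariant. The first contributes a continuous radial positive definite function, which has the stated form by Bochner's theorem. The second contributes nothing at $z\neq0$. ∎

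*Proof of Corollary 3.* The isometry group of the plane is solvable, hence amenable as a discrete group. Averaging a $k$-colouring with an invariant mean gives an isometry-invariant random $k$-colouring $\xi$. The function
$$\Pr(\xi_0=\xi_z)-\frac1k=\sum_{i=1}^k\mathbb E\Big(1_{\xi_0=i}-\frac1k\Big)\Big(1_{\xi_z=i}-\frac1k\Big)$$
is radial and positive definite. By Theorem 2 it tends to $\nu(\{0\})\ge0$ as $|z|\to\infty$. So $\Pr(\xi_0=\xi_z)>0$ for all large $|z|$, and the original colouring has a monochromatic pair at distance $|z|$. ∎

## 3. The triangles through a point

From now on, fix a non-equilateral triangle $T$ with side lengths $a_1,a_2,a_3$. Call a copy of $T$ *split* if it has exactly two colours. We must show that no colouring splits every copy.

Let $V=\{v\in\mathbb C:|v|\in\{a_1,a_2,a_3\}\}$. Define a graph on $V$ by putting $v\sim w$ when $\{0,v,w\}$ is a copy of $T$. Every vertex has between one and four neighbours. Fix $v_0\in V$. Let $S$ be the countable set of vertices reachable from $v_0$ by a walk of even length, and let $\Lambda$ be the additive group generated by $S$.

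**Lemma 5.**

1. *The set reachable from $v_0$ by a walk of odd length is $-S$.*
2. *$S$ contains vectors of all the lengths $a_1,a_2,a_3$, and it contains three non-collinear points.*
3. *Either $S=-S$, or $\Lambda$ is dense in $\mathbb C$.*

*Proof.* If $v\sim w$, then
$$v\sim w\sim w-v\sim-v\sim-w\sim v-w\sim v.$$
This gives (1) and the assertion about lengths.

Take $v=v_0$ in this hexagon. Each angle $A$ of $T$ is enclosed by an adjacent pair $v'\sim w'$ with $v'\in S$. The reflection of $v'$ in the line $\mathbb Rw'$ is also adjacent to $w'$, and it equals $e^{\pm2iA}v'$. Rotations are automorphisms of the graph, so $e^{2iA}S=S$.

Let $\Gamma$ be the group generated by these three rotations. It contains a non-real element, which completes (2).

If $-1\in\Gamma$, then $S=-S$. Suppose that $-1\notin\Gamma$ and $\Lambda$ is not dense. A nonzero proper closed subgroup of $\mathbb C$ invariant under a non-real rotation is a lattice. The crystallographic restriction then gives $|\Gamma|=3$. So all angles of $T$ are multiples of $\pi/3$, and $T$ is equilateral, a contradiction. ∎

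Let $\mathcal W$ be the set of walks $(v_1,v_2,v_3)$ with $v_1\sim v_2\sim v_3$. Both $V$ and $\mathcal W$ are finite unions of rotation orbits. Give each the probability measure that is uniform on every orbit and weights the orbits equally. "Almost every copy" refers to Haar measure on the isometry group.

We also use the group $G=\mathbb C\times\mathbb R$, with
$$(x,\theta)(x',\theta')=(x+e^{i\theta}x',\theta+\theta').$$
It acts on the plane by $(x,\theta)p=x+e^{i\theta}p$. Lebesgue measure on $G$ is both left- and right-invariant.

**Lemma 6.** *Let $f:\mathbb C\to\{0,1\}$ and $E\subset\mathbb C$ be measurable. Suppose that $f(x+v_1)=f(x+v_3)$ for almost every $(x,(v_1,v_2,v_3))\in E\times\mathcal W$. Then for almost every $x\in E$, the function $v\mapsto f(x+v)$ is almost everywhere constant on $V$.*

*Proof.* For almost every $g\in E\times\mathbb R$, the value $f(gs)$ is the same for all $s\in S$. Choose non-collinear $s_1,s_2,s_3\in S$, and put $f_k(g)=f(gs_k)$. Let $\rho_k(t)\in G$ be rotation through $t$ about $s_k$. Then $f_k(g\rho_k(t))=f_k(g)$.

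Put $B_\varepsilon=\{(x,\theta):|x|,|\theta|<\varepsilon\}$. The generators $(-is_k,1)$ of the three rotation groups are linearly independent. So for small $\varepsilon$, every $h\in B_{2\varepsilon}$ is a product $\rho_1(t_1)\rho_2(t_2)\rho_3(t_3)$ with $t_k=O(\varepsilon)$.

Let $x_0$ be a density point of $E$, let $g_0=(x_0,\theta_0)$, and choose $g$ uniformly in $g_0B_\varepsilon$. Each of
$$g\rho_1(t_1),\qquad g\rho_1(t_1)\rho_2(t_2),\qquad gh$$
is uniform on a set of measure $|B_\varepsilon|$ inside $g_0B_{O(\varepsilon)}$. With probability $1-o(1)$, therefore, $f_1=f_2=f_3$ at all three points, and then $f_1(g)=f_1(gh)$. The error is uniform in $\theta_0$ and $h$.

Integrating over $h$ shows that $f_1$ agrees at two independent points of $g_0B_\varepsilon$ with probability $1-o(1)$. Hence its mean over $g_0B_\varepsilon$ is within $o(1)$ of $\{0,1\}$, uniformly in $\theta_0$. This mean is continuous in $\theta_0$, so its oscillation in $\theta_0$ is $o(1)$.

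By Lebesgue differentiation in $G$, the function $f_1(x_0,\cdot)$ is almost everywhere constant for almost every $x_0\in E$. Since $S$ meets each circle of $V$, the lemma follows. ∎

## 4. Making the colouring measurable

**Proposition 7.** *If some colouring splits every copy of $T$, then some measurable map from $\mathbb C$ to a compact metric space splits almost every copy.*

Let $c$ be the given colouring, and fix a right-invariant mean on the discrete isometry group. For a finite set of points, choose a random partition, giving each partition the mean of the set of isometries $g$ for which $c\circ g$ induces it. Give its blocks independent uniform labels in $[0,1]$.

These laws are consistent. Kolmogorov's theorem yields an isometry-invariant random field $(\xi_z)_{z\in\mathbb C}$ in which each fixed copy of $T$ is almost surely split.

Let $H$ be the $L^2$ space of this field. The subspace $H_c$ contains the constants and is closed under conjugation and absolute values. Hence $H_c=L^2(\mathcal A)$ for an invariant σ-algebra $\mathcal A$. Let $\mu_z$ be the conditional law of $\xi_z$ given $\mathcal A$.

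Let $\mathcal F\subset\mathcal A$ be generated by all the $\mu_z$. Then $\mu_z$ is also the conditional law of $\xi_z$ given $\mathcal F$. For continuous $\varphi$, the map $z\mapsto\mu_z(\varphi)$ is continuous in $L^2$, and an isometry $g$ sends $\mu_z(\varphi)$ to $\mu_{gz}(\varphi)$. Polynomials in these variables are dense in $L^2(\mathcal F)$. So the whole isometry group acts strongly continuously on $L^2(\mathcal F)$.

**Lemma 8.** *For $x\ne y$, the labels $\xi_x$ and $\xi_y$ are conditionally independent given $\mathcal F$.*

*Proof.* We may take $x=0$. For real continuous $\varphi,\psi$, put
$$F=\varphi(\xi_0)-\mu_0(\varphi),\qquad F'=\psi(\xi_0)-\mu_0(\psi).$$
By Proposition 4, the translates of $F'$ are mutually orthogonal. For bounded $\mathcal F$-measurable $h$, consider
$$\mathbb E[hF\,\tau_{uy}F']=\mathbb E[(R_u^{-1}h)F\,\tau_yF'],\qquad u\in\mathbb T.$$
By Bessel's inequality, the left side vanishes for all but countably many $u$. The right side is continuous in $u$. So both vanish at $u=1$. Thus $\mathbb E[F\,\tau_yF'\mid\mathcal F]=0$, as required. ∎

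For finite signed measures on $[0,1]$, define the positive semidefinite form
$$[\alpha,\beta]=\sum_i\alpha(\{i\})\beta(\{i\}).$$
It is the mass that $\alpha\otimes\beta$ gives to the diagonal, so it is a Borel function on pairs of probability measures. Put $n_x=[\mu_x,\mu_x]$.

**Lemma 9.** *For each copy $\{x,y,z\}$ of $T$, the following hold almost surely.*

- *(a) $[\mu_x,\mu_y]+[\mu_y,\mu_z]+[\mu_z,\mu_x]=1$.*
- *(b) The measures $\mu_x,\mu_y,\mu_z$ lie on an affine line.*
- *(c) They do not all have the same atomic part.*

*Proof.* Exactly one pair of the three labels is equal. Lemma 8 therefore gives (a).

Whenever two of the three labels agree, the cyclic sum of $\varphi(\xi_x)\psi(\xi_y)-\psi(\xi_x)\varphi(\xi_y)$ is zero. Taking conditional expectations gives
$$(\mu_y-\mu_x)(\varphi)\,(\mu_z-\mu_x)(\psi)=(\mu_y-\mu_x)(\psi)\,(\mu_z-\mu_x)(\varphi).$$
Letting $\varphi,\psi$ range over a countable dense family proves (b).

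For (c), name the vertices $p,q,r$ so that $|q-r|$ differs from both other side lengths. Call a pair at distance $|p-q|$ or $|p-r|$ a *leg*. A leg can be completed to a copy of $T$ by four distinct *apexes*, which form a rectangle.

For a leg $xy$, let $A(x,y)$ be the event that $\mu_x,\mu_y$ have the same atomic part and $n_x=1/3$. By (a), it suffices to prove that $A(p,q)$ is null.

*Claim.* Almost surely on $A(x,y)$, the laws at $x$, $y$ and the four apexes are all uniform on the same three labels. Moreover, each label occurs an even number of times among the apexes.

To prove the claim, condition on $\mathcal F$. Let $z_1,\dots,z_4$ be the apexes. For an atom $i$ of $\mu_x$, put
$$m_i=\mu_x(\{i\}),\qquad t_i=\frac14\sum_k\mu_{z_k}(\{i\}),$$
and let $N_i$ count the apexes labelled $i$. By (a),
$$\sum_im_it_i=\frac13.\tag{2}$$

We have $\mathbb EN_i=4t_i$. Pairwise independence gives $\mathbb EN_i^2\le4t_i+12t_i^2$, with equality only if all four numbers $\mu_{z_k}(\{i\})$ agree.

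If $N_i>0$, then either exactly one of $\xi_x,\xi_y$ equals $i$, or $\xi_x=\xi_y\neq i$. Together with Cauchy–Schwarz, this gives
$$\frac{4t_i}{1+3t_i}\le\Pr(N_i>0)\le2m_i(1-m_i)+\frac13-m_i^2=\frac23-3\Big(m_i-\frac13\Big)^2.\tag{3}$$

Hence $t_i\le1/3$. By (2), $\sum_i m_i=1$ and every $t_i$ equals $1/3$. So equality holds throughout (3). It follows that $m_i=\mu_{z_k}(\{i\})=1/3$. Equality in Cauchy–Schwarz makes $N_i$ constant on $\{N_i>0\}$, with value $(4/3)/(2/3)=2$. This proves the claim.

By the claim, $A(p,q)$ implies $A(p,r)$. Since $p+r-q$ is an apex of $pr$, this in turn implies $A(p+r-q,r)$. The last event is the translate of $A(p,q)$ by $r-q$, so it has the same probability. Thus $A(p,q)$ is invariant, up to null sets, under translation by $r-q$.

The same holds for $r'-q$, where $r'$ is the reflection of $r$ in the line $pq$. Hence $A(p,q)$ is invariant under translation by $d=r-r'$.

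Write the apexes of $pq$ as $r',r'+d,s,s+d$. On $A(p,q)$, the claim applies to their translates by $kd$ for all $k\ge0$. All these points have the same uniform law on three labels. If $\xi_{r'}\ne\xi_s$, the parity assertion gives inductively
$$\{\xi_{r'+kd},\xi_{s+kd}\}=\{\xi_{r'},\xi_s\}\qquad(k\ge0).$$
So with conditional probability at least $2/3$, the sequence $(\xi_{r'+kd})_k$ omits one of the three labels. But its terms are pairwise independent and uniform, so by Chebyshev's inequality every label appears almost surely. Hence $A(p,q)$ is null. ∎

Parts (a) and (b) have the following consequence.

> **(R)** If $n_x\ne n_y$, then $\mu_z$ is the same for all copies $\{x,y,z\}$ of $T$.

Indeed, write $\mu_z=\mu_x+t(\mu_y-\mu_x)$. Then (a) is a linear equation in $t$ with coefficient $n_y-n_x$.

**Lemma 10.** *There is a random variable $M$ such that, for each copy $\{x,y,z\}$, the median of $n_x,n_y,n_z$ is almost surely $M$.*

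*Proof.* Two copies sharing a side $xy$ have the same median. This is clear if $n_x=n_y$, and otherwise it follows from (R). Two half-turns about midpoints of sides translate a triangle by a side vector. So the median $M$ of a fixed copy is invariant under the lattice $L$ spanned by its sides.

The orthogonal projections of $L^2(\mathcal F)$ onto the $L$-invariant vectors and the $uL$-invariant vectors commute. For all but countably many $u\in\mathbb T$, the dual lattices meet only in $0$, so $L+uL$ is dense. For such $u$, the product of these projections is the projection $Q$ onto the translation-invariant vectors. Therefore
$$\langle M,R_uM\rangle=\langle QM,R_uM\rangle.$$
Letting $u\to1$ gives $M=QM$.

Now let $M'$ be the median of another copy. Both $M$ and $M'$ are translation-invariant, and so is $B=\{M<M'\}$. At least two vertices of the first copy satisfy $n_x\le M$. By stationarity,
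$$\Pr(B\cap\{n_0\le M\})\ge\tfrac23\Pr(B).$$
Likewise $\Pr(B\cap\{n_0\ge M'\})\ge\frac23\Pr(B)$. These two events are disjoint, so $\Pr(B)=0$. By symmetry, $M=M'$. ∎

*Proof of Proposition 7.* The field $\mu$ takes values in the compact metrizable space of probability measures on $[0,1]$, and it is continuous in probability. It therefore has a jointly measurable version. By Fubini's theorem, fix an outcome for which Lemmas 9 and 10 hold for almost every copy. We show that the colouring $x\mapsto\mu_x$ splits almost every copy.

Let $E=\{x:n_x\ne M\}$. For a copy avoiding $E$, the three measures lie on a line $\alpha+t\delta$, and $[\delta,\delta]>0$ by (c). The quadratic $[\alpha+t\delta,\alpha+t\delta]$ takes the value $M$ at most twice. So there are exactly two distinct measures.

If a vertex $x$ lies in $E$, then no other vertex $y$ has $n_y=n_x$, because that value would be the median. By (R), $\mu_{x+v_1}=\mu_{x+v_3}$ almost everywhere on $E\times\mathcal W$. Apply Lemma 6 to the preimages of a countable separating family of Borel sets. It shows that $\mu$ is almost everywhere constant on $x+V$, for almost every $x\in E$. Thus the other two vertices have the same colour, and by (c) the copy is split. ∎

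## 5. Making the colouring locally constant

**Proposition 11.** *Suppose that a measurable map $c$ from $\mathbb C$ to a compact metric space splits almost every copy of $T$. Then there are a dense open set $U$ and a locally constant colouring of $U$ that splits every copy contained in $U$.*

*Proof.* An *edge* is a pair $(x,x+v)$ with $v\in V$. Call $x$ *active* if $c(x+v)=c(x)$ for a set of $v\in V$ of positive measure. Almost every monochromatic edge has two active endpoints.

Let $D$ be the union of the null colour classes. The set $\{(y,y')\in D^2:c(y)=c(y')\}$ is null. The map $(x,v,v')\mapsto(x+v,x+v')$ pulls null sets back to null sets, because $v-v'$ has an absolutely continuous law. Hence almost every point of $D$ is inactive.

Recolour $D$ and all inactive points with one new colour $*$. This leaves the pattern of equal colours unchanged on almost every copy. There are now countably many colours. Almost every point not coloured $*$ is active, and almost no monochromatic edge has colour $*$.

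Say that $(v_1,v_2,v_3)\in\mathcal W$ *pins* $x$ if
$$c(x+v_1)\ne c(x+v_2)=c(x+v_3).$$
Outside a null set, the two triangles at $x$ are split. Pinning then forces $c(x)=c(x+v_1)$, and none of the four points has colour $*$.

*Almost every point not coloured $*$ is pinned by a set of walks of positive measure.* To see this, let $E$ be the set of exceptions of a colour $i\ne*$. Take a generic point of $E\times\mathcal W$ with $c(x+v_1)=i$. Then $c(x+v_2)=j\neq i$ and $c(x+v_3)\in\{i,j\}$. As the walk does not pin $x$, we get $c(x+v_3)=i$. Reversing the walk gives the converse. By Lemma 6, for almost every $x\in E$ the indicator of colour $i$ is almost everywhere constant on $x+V$. The value 1 would give monochromatic copies, and the value 0 would make $x$ inactive. So $E$ is null.

Now choose four independent random walks: $w=(v_1,v_2,v_3)$, and $w_k=(v_{k1},v_{k2},v_{k3})$ for $k=1,2,3$. For $i\ne*$, let $\pi_i(x)$ be the probability that each $w_k$ pins $x+v_k$ and that
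$$i=c(x+v_1+v_{11})\ne c(x+v_2+v_{21})=c(x+v_3+v_{31}).$$

This event depends only on the colours of the nine points $x+v_k+v_{kl}$. Each offset $v_k+v_{kl}$ has an absolutely continuous law. Also $c(\cdot+t)\to c$ locally in measure as $t\to0$, with the discrete metric on colours. Hence $\pi_i$ is continuous.

For almost every $x$, the inequality $\pi_i(x)>0$ forces $c(x)=i$: apply the pinning rule first at the points $x+v_k$ and then at $x$. Conversely, almost every $x$ of colour $i$ is pinned with positive probability. The three points involved are not coloured $*$, so they are themselves pinned with positive probability. Thus $\pi_i(x)>0$.

So the open set $U_i=\{\pi_i>0\}$ agrees with colour class $i$ up to a null set. In particular these open sets are disjoint. Let $U_*$ be the interior of the complement of their union. Almost every point of $U_*$ has colour $*$.

The set $U=U_*\cup\bigcup_iU_i$ is open and dense, and colouring by the index agrees with $c$ almost everywhere on $U$. A non-split copy in $U$ would give an open set of non-split copies, which is impossible. ∎

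## 6. Proof of Theorem 1

Suppose Theorem 1 fails for $T$. By Propositions 7 and 11, there is a locally constant colouring $c$ of a dense open set $U$ that splits every copy in $U$. Call the components of $U$ *cells*.

Let $X\subset\mathbb C$ be finite, and let $O\subset G$ be open and connected. The set $O^\circ=\{g\in O:gX\subset U\}$ is open and dense in $O$. A function on $O^\circ$ is *determined by* $X'\subset X$ if its value at $g$ depends only on which cells contain the points $gp$, $p\in X'$.

**Lemma 12.** *Suppose a function on $O^\circ$ is determined by $X$. Suppose it is also determined by $X\setminus\{p\}$ for every $p\in X$ with $Op\not\subset U$. Then it is constant.*

*Proof.* For $p\ne q$, put $D_{pq}=\{g:gp\notin U,\ gq\notin U\}$. This set is closed and nowhere dense. We first show that $O\setminus D_{pq}$ is connected.

Let $O_1$ be a component of $O\setminus D_{pq}$, and let $K$ be its closure in $O$. Write $\rho_p(t)$ for rotation about $p$. Suppose that $g\in K$ and the arc $\{g\rho_p(t):t\text{ between }0\text{ and }t_0\}$ lies in $O$. Approximate $g$ by points $g_n\in O_1$ with $g_np\in U$. For large $n$, the corresponding arc from $g_n$ lies in $O$ and avoids $D_{pq}$, so it stays in $O_1$. Hence $g\rho_p(t_0)\in K$. The same holds for rotations about $q$.

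The generators of these two flows differ by a translation perpendicular to $p-q$, and their bracket is a nonzero translation parallel to $p-q$. Together with the bracket, they therefore span the tangent space of $G$. By the Chow–Rashevskii theorem, any two points of $O$ are joined within $O$ by finitely many such arcs. So $K=O$, and $O_1$ is the only component.

Remove the sets $D_{pq}$, for distinct $p,q\in X$, one at a time. What remains is the set of $g\in O$ for which at most one point of $gX$ lies outside $U$, and it is still open and connected. By hypothesis, each of its points has a neighbourhood on which the function is constant wherever it is defined. The function therefore extends to a locally constant function on a connected set. ∎

For $x,y\in U$, let $e(x,y)=1$ if $c(x)=c(y)$, and let $e(x,y)=0$ otherwise. Every copy in $U$ satisfies
$$e(x,y)+e(y,z)+e(z,x)=1.\tag{4}$$

Write $e_g(p,q)=e(gp,gq)$. Given a walk $w_0\sim\dots\sim w_\ell$ in $V$, an alternating sum of (4) gives
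$$e_g(p,p+w_0)-(-1)^\ell e_g(p,p+w_\ell)=\sum_{j=0}^{\ell-1}(-1)^j\big(1-e_g(p+w_j,p+w_{j+1})\big),\tag{5}$$
whenever $g$ maps all these points into $U$. The right side does not involve the colour of $gp$.

**Claim.** *For each $k$, the function $e$ is constant on the pairs of points of $U$ at distance $a_k$.*

We follow the two cases of Lemma 5(3).

**Case 1: $S=-S$.** Every $v\in S$ lies on a closed walk of odd length, and so does $-v$. By (5), $2e_g(0,v)$ can be expressed without the colour of $g0$, and also without the colour of $gv$. Apply Lemma 12 with $O=G$ and with $X$ containing all the points used. It shows that $e_g(0,v)$ is constant on a dense set of $g$, and hence wherever it is defined. Since $S$ contains vectors of each length $a_k$, the claim follows.

**Case 2: $\Lambda$ is dense.** A *signed path* is a sequence of points $p_0,\dots,p_m$ with signs $\epsilon_1,\dots,\epsilon_m\in\{\pm1\}$ such that $\epsilon_j(p_j-p_{j-1})\in S$. Its *height* is
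$$\sigma(g)=\sum_{j=1}^m\epsilon_j\,e_g(p_{j-1},p_j).$$

At an interior index $j$, we have $p_{j-1}-p_j\in-\epsilon_jS$ and $p_{j+1}-p_j\in\epsilon_{j+1}S$. By Lemma 5(1), these two vectors are joined by a walk whose length $\ell$ satisfies $(-1)^\ell=-\epsilon_j\epsilon_{j+1}$. So (5) expresses
$$\epsilon_je_g(p_{j-1},p_j)+\epsilon_{j+1}e_g(p_j,p_{j+1})$$
without the colour of $gp_j$. Repeated visits to one point use disjoint pairs of steps. Thus we can eliminate from $\sigma$ the colour of any one point other than the endpoints.

Put $O_q=\{g\in G:gq\in U\}$. Apply Lemma 12 on each component of $O_{p_0}\cap O_{p_m}$, with $X$ containing the path and the auxiliary points used in (5). It shows that $\sigma$ extends uniquely to a locally constant integer-valued function on $O_{p_0}\cap O_{p_m}$.

For each $q\in\Lambda$, choose a signed path from $0$ to $q$, and call its height $\sigma_q$. Use the trivial path for $q=0$, and a single positive step for $q\in S$. The difference $\sigma_q-\sigma_p$ is the height of a signed path from $p$ to $q$. It therefore extends to a locally constant function
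$$\kappa_{pq}:O_p\cap O_q\to\mathbb Z.$$
The identity $\kappa_{pq}+\kappa_{qr}=\kappa_{pr}$ holds on a dense subset of each triple intersection, and hence on all of it.

Since $\Lambda$ is dense, the sets $O_q$, $q\in\Lambda$, cover $G$. The functions $\kappa_{pq}$ are thus the transition functions of a covering space of $G$ with fibre $\mathbb Z$. As $G\cong\mathbb R^3$ is simply connected, this covering has a section. So there are locally constant functions $\lambda_q:O_q\to\mathbb Z$ with $\kappa_{pq}=\lambda_q-\lambda_p$.

The fibres of $g\mapsto gq$ are connected. Hence $\lambda_q(g)=h_q(gq)$ for a locally constant function $h_q$ on $U$. Choose $v\in S$ with $|v|=a_k$. For all $x,y\in U$ at distance $a_k$, we obtain $e(x,y)=h_v(y)-h_0(x)$. Put $f_k=(h_v-h_0)/2$. By the symmetry of $e$,
$$e(x,y)=f_k(x)+f_k(y)\qquad(|x-y|=a_k).\tag{6}$$

Let $t_k$ be the vertex of $T$ opposite the side of length $a_k$. By (4) and (6), whenever $gT\subset U$,
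$$(f_2+f_3)(gt_1)+(f_3+f_1)(gt_2)+(f_1+f_2)(gt_3)=1.$$
Each summand is determined by its own vertex, and also by the other two vertices. By Lemma 12, each is constant. So $f_1,f_2,f_3$ are constant on $U$, and (6) proves the claim.

**Conclusion.** By the claim and (4), there is a $k$ such that every pair in $U$ at distance $a_k$ is monochromatic. Take $X=\{0,a_k\}$ and $O=G$. The function $g\mapsto c(g0)$ is determined by either point of $X$, so it is constant by Lemma 12. Thus $c$ is constant on $U$. But $U$ is open and dense, so it contains a copy of $T$, and that copy is split. This contradiction proves Theorem 1. ∎
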